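\documentclass[leqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{props}[thm]{Proposition}
\newtheorem{propty}[thm]{Property}
\newtheorem*{conclusion*}{Conclusion}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\diam}{diam}

\title[Diameters, laws and residual finiteness growth]
{Symmetric groups have diameter $n^{O(\log n)}$; transitive groups, short laws,
and residual finiteness growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Cayley graph of $\Sym(n)$ or $\Alt(n)$ has diameter at most
$\exp(O(\log^2 n))$. This improves the bound $\exp(O(\log^4 n\,\log\log n))$ of
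Helfgott and Seress. The proof is elementary and does not use the classification
of finite simple groups.

Next, with the help of the classification, we extend the bound to all transitive
permutation groups of degree $n$.

Finally, we show that $\Sym(n)$ satisfies a law of length $\exp(O(\log^2 n))$.
Consequently, the non-normal residual finiteness growth of a non-abelian free
group is at least $\exp(c\sqrt{\log L})$ at word length $L$, which strengthens a
theorem of Kozma and Thom.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Consider a residually finite group $\Gamma$ with a fixed finite generating set.
For $g\neq 1$, let $D_g$ be the least index of a subgroup of $\Gamma$ that does
not contain $g$, and let $D_\Gamma(L)$ be the maximum of $D_g$ over the
non-trivial elements of length at most $L$. The function $D_\Gamma$ is the
\emph{non-normal residual finiteness growth}, or \emph{divisibility function}, of
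$\Gamma$. Allowing only normal subgroups gives the residual finiteness growth of
Bou-Rabee \cite{BR}. Both functions can be prescribed with great freedom.
Darbinyan \cite{Dar} realizes every non-decreasing function above
$\exp(\varepsilon L\log L)$, up to equivalence, as a residual finiteness growth,
and Bradford \cite{Bra} proves realization theorems for both versions.

For the free group $F_2$, on the other hand, neither function is known. The
non-normal one is governed by the symmetric groups: a word lies in all subgroups
of index at most $n$ exactly when it is a law of $\Sym(n)$. Kozma and Thom
\cite{KT} showed how to construct short laws from bounds on the diameters of the
Cayley graphs of $\Sym(n)$ and $\Alt(n)$, and the diameter is the dominant term
in their estimate.

For a finite group $G$, let $\diam(G)$ be the largest diameter of a Cayley graph
of $G$, over all generating sets. A long-standing conjecture, which is the
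alternating case of Babai's conjecture \cite[Conjecture 1.7]{BS92}, predicts that
$\diam(\Alt(n))$ is polynomial in $n$. Babai and Seress \cite{BS88} proved the
bound $\exp((1+o(1))\sqrt{n\log n})$. Helfgott and Seress \cite{HS}, using the
classification of finite simple groups, proved the bound
$\exp(O(\log^4 n\,\log\log n))$, which to our knowledge has remained the best
one. Our main result is the following.

\begin{thm}[Theorem \ref{thm-diam-COPY}]
\label{thm-diam}
If $n$ is sufficiently large and $G$ is $\Sym(n)$ or $\Alt(n)$, then
\[
\diam(G)\le \exp(250\log^2 n).
\]
\end{thm}

\begin{rem}
The proof of Theorem \ref{thm-diam} uses only counting and linear algebra. In
particular, it is independent of the classification. We have not optimized the
constant. The polynomial bound remains open; see Remark \ref{rem-limits}.
\end{rem}

\subsubsection{Transitive permutation groups}

Combined with a reduction from \cite{BS92}, the theorem of Helfgott and Seress
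bounds the diameter of every transitive group of degree $n$ by
$\exp(O(\log^4 n\,\log\log n))$. Our bound extends to these groups as well.

\begin{thm}[Theorem \ref{thm-trans-COPY}]
\label{thm-trans}
There is a constant $C$ such that every transitive permutation group $H$ of
degree $n$ satisfies $\diam(H)\le\exp(C\log^2 n)$.
\end{thm}

\begin{rem}
The reduction in \cite{BS92} loses a factor $\exp(O(\log^3 n))$, so we go through
it again with closer bookkeeping. The new ingredient is Theorem \ref{thm-diam}.
For recent diameter bounds for arbitrary finite groups, with applications to the
growth of residually finite groups, see Eberhard, Maini, Sabatini and Tracey
\cite{EMST}.
\end{rem}

\subsubsection{Laws and residual finiteness growth}

Let $\alpha(n)$ be the length of a shortest non-trivial word $w\in F_2$ such that
$w(g,h)=1$ for all $g,h\in\Sym(n)$. Bogopolski asked whether
$D_{F_2}(L)=O(\log L)$, and Bou-Rabee and McReynolds \cite{BM} showed that this
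is not so. Kozma and Thom \cite{KT} then proved
\[
\alpha(n)\le\exp(C\log^4 n\,\log\log n),\qquad
D_{F_2}(L)\ge\exp\Big(c\Big(\frac{\log L}{\log\log L}\Big)^{1/4}\Big).
\]
In the other direction, Buskin \cite{Bus} proved $D_{F_2}(L)\le L/2+2$, and
Beker, Mili\'cevi\'c and Mrazovi\'c \cite{BMM} lowered this to $2L/5+O(1)$.
Inserting Theorem \ref{thm-diam} into the construction of Kozma and Thom gives
the next result.

\begin{thm}[Theorem \ref{thm-laws-COPY}]
\label{thm-laws}
There is a constant $C$ such that $\alpha(n)\le\exp(C\log^2 n)$ for all $n\ge2$.
\end{thm}

\begin{cor}
There is a constant $c>0$ with the following property. If $\Gamma$ is a finitely
generated residually finite group with a non-abelian free subgroup, then
\[
D_\Gamma(L)\ge\exp\big(c\sqrt{\log L}\big)
\]
for all sufficiently large $L$. In particular, this holds for $\Gamma=F_2$.
\end{cor}

\begin{proof}
Let $g,h\in\Gamma$ freely generate a free group and have length at most
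$\lambda$. Put $n=\lfloor\exp\sqrt{C^{-1}\log(L/\lambda)}\rfloor$. By Theorem
\ref{thm-laws}, $\Sym(n)$ has a non-trivial law $w$ of length at most
$L/\lambda$. The element $w(g,h)$ is non-trivial and has length at most $L$. It
acts trivially on the cosets of any subgroup of index at most $n$, so it belongs
to that subgroup. Hence $D_\Gamma(L)\ge n+1$, and $c=(2C)^{-1/2}$ works.
\end{proof}

\subsection{Plan of the paper}

To bound the diameter, it suffices to find one short $3$-cycle. We look for short
elements that act as a $3$-cycle on a random set of $m$ points, with no condition
outside that set, and we increase $m$ until it reaches $n$. Section
\ref{sec-def} sets this up in terms of \emph{good} $m$-tuples. Two steps then
alternate. In Section \ref{sec-extend} we show that if almost all tuples of some
length $m$ are good, then a polynomially small proportion remain good after the
length is increased by about $m\log m/\log n$. In Section \ref{sec-threshold} we
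show that such a proportion becomes ``almost all'' again once we give back part
of the increase. Section \ref{sec-diam} carries out the iteration. Sections
\ref{sec-trans} and \ref{sec-laws} contain the applications. They use the
classification, and neither depends on the other.

Several ingredients come from earlier work. Lemma \ref{lem-bochert} is Bochert's
argument \cite{Boc}, applied to a set in place of a subgroup. Large setwise
stabilizers obtained by counting, and the adaptation of classical arguments about
permutation groups to sets, are central in \cite{HS}, which builds on Pyber
\cite{Pyb}. Conjugation by a random walk that mixes short tuples is used by
Babai, Beals and Seress \cite{BBS}. Section \ref{sec-threshold} rests on the
principle that a highly symmetric monotone property has a sharp threshold, due to
Friedgut, Kalai and Bourgain \cite{FK,BK}, and on the harmonic analysis of
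designs \cite{Del}. Our contribution is to apply that principle to good tuples
and to combine it with Bochert's argument in a loop.

\subsection{Notations and conventions}

Logarithms are natural unless a base is shown, and $[m]=\{1,\dots,m\}$.
Permutations act on the right. Given a generating set $A$, we write $|g|$ for the
word length with respect to $A\cup A^{-1}$. For a finite set $Z$, the space
$L^2(Z)$ consists of the real functions on $Z$, with the inner product and norm
$\|\cdot\|$ of the uniform probability measure. Its subspace of functions of mean
zero is $L^2_0(Z)$.

\section{Definition of good tuples}
\label{sec-def}

In Sections \ref{sec-def}--\ref{sec-diam}, $n$ exceeds a suitable absolute
constant, $G$ is $\Sym(n)$ or $\Alt(n)$, and $A$ generates $G$. Passing to a
minimal generating subset of $A$ does not decrease word lengths, so we may assume
that $|A|\le\log_2|G|\le n^2$. We fix
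\begin{equation}
\label{eq-KT}
K=\lceil 100\log n\rceil,\qquad T=n^{2K+10}.
\end{equation}

For $m\le n$, let $X_m$ be the set of tuples $x=(x_1,\dots,x_m)$ of distinct
elements of $[n]$. For $k\le m$, write $x|_k=(x_1,\dots,x_k)$. The group $G$ acts
on the entries of a tuple and $\Sym(m)$ acts on its positions:
\[
(xg)_i=x_ig\quad(g\in G),\qquad (\sigma x)_i=x_{i\sigma}\quad(\sigma\in\Sym(m)).
\]
The first is a right action, the second is a left action, and they commute. Put
\[
d(x,y)=\min\{|g| : xg=y\},\qquad \ell_x(\sigma)=d(x,\sigma x),
\]
where the minimum of the empty set is $\infty$. The function $d$ is symmetric and
satisfies the triangle inequality.

\begin{df}
Let $3\le m\le n$. A tuple $x\in X_m$ is \textbf{$R$-good} if
$\ell_x((1\,2\,3))\le R$. This means that some $g\in G$ with $|g|\le R$ satisfies
\[
x_1g=x_2,\quad x_2g=x_3,\quad x_3g=x_1,\quad x_ig=x_i\ \ (4\le i\le m).
\]
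We call such a $g$ a \textbf{witness}. The proportion of $R$-good tuples in $X_m$
is denoted by $p(m,R)$.
\end{df}

\subsection{Basic properties}

\begin{propty}
\label{pr-length}
For $x\in X_m$ and $\sigma,\tau\in\Sym(m)$,
\[
\ell_x(\sigma^{-1}\tau)=d(\sigma x,\tau x),\qquad
\ell_x(\sigma^{-1})=\ell_x(\sigma),\qquad
\ell_x(\sigma\tau)\le\ell_x(\sigma)+\ell_x(\tau).
\]
\end{propty}

\begin{proof}
As the two actions commute, $\Sym(m)$ preserves $d$. This gives the two
equalities. It also gives
$d(x,\sigma\tau x)\le d(x,\sigma x)+d(\sigma x,\sigma\tau x)
=\ell_x(\sigma)+\ell_x(\tau)$.
\end{proof}

\begin{propty}
\label{pr-conj}
For every $3$-cycle $\gamma\in\Sym(m)$, the proportion of $x\in X_m$ with
$\ell_x(\gamma)\le R$ equals $p(m,R)$.
\end{propty}

\begin{proof}
Write $\gamma=\sigma^{-1}(1\,2\,3)\sigma$. Then
$\ell_x(\gamma)=\ell_{\sigma x}((1\,2\,3))$, and $x\mapsto\sigma x$ is a
bijection of $X_m$.
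\end{proof}

\begin{propty}
\label{pr-start}
If $3\le m\le n-2$, then $d(x,y)\le n^m$ for all $x,y\in X_m$. In particular,
$p(m,n^m)=1$.
\end{propty}

\begin{proof}
The group $G$ is transitive on $X_m$, so the Schreier graph of this action is
connected. It has at most $n^m$ vertices.
\end{proof}

\begin{propty}
\label{pr-end}
If $p(n,R)>0$, then $|g|\le n(R+2n^3)+1$ for all $g\in G$.
\end{propty}

\begin{proof}
A witness for a tuple in $X_n$ is a $3$-cycle of length at most $R$. By Property
\ref{pr-start} with $m=3$, it can be conjugated to any other $3$-cycle by an
element of length at most $n^3$. Every even permutation is a product of at most
$n$ $3$-cycles. If $G=\Sym(n)$, then $A$ contains an odd permutation.
\end{proof}

\section{From almost all tuples to some longer tuples}
\label{sec-extend}

We first show that if almost all tuples are good, then half of the tuples lie in
a single small ball.

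\begin{lem}
\label{lem-connect}
Let $1\le k\le n-2$, and suppose that $p(k+2,R)\ge1-\frac1{4k}$. Then there is
$z\in X_k$ such that $d(x,z)\le2kR$ for at least half of all $x\in X_k$.
\end{lem}

\begin{proof}
Let $w$ be a uniformly random element of $X_n$. By a \emph{replacement} we mean a
transposition $\tau=(i\ i')\in\Sym(n)$ with $i\le k<i'$. The tuple $(\tau w)|_k$
is obtained from $w|_k$ by replacing the entry $w_i$ with $w_{i'}$. Choose
$i''>k$ different from $i'$. The tuple consisting of $w_i,w_{i'},w_{i''}$,
followed by the other $k-1$ entries of $w|_k$, is uniform in $X_{k+2}$. Any
witness for it maps $w|_k$ to $(\tau w)|_k$. Hence
\begin{equation}
\label{eq-step}
\Pr\big[\,d(w|_k,(\tau w)|_k)>R\,\big]\le\frac1{4k}.
\end{equation}

Any tuple in $X_k$ can be turned into any other tuple $y\in X_k$ in at most $2k$
moves, each of which replaces one entry with a value not currently in use. To do
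so, treat the positions $i=1,\dots,k$ in order. If $y_i$ occupies a later
position, first replace it there with an unused value. Then put $y_i$ in position
$i$, unless it is there already.

Fix $\sigma\in\Sym(n)$, and apply this to $(1,\dots,k)$ and
$(1\sigma,\dots,k\sigma)$, keeping the unused values in positions $k+1,\dots,n$.
We obtain replacements $\tau_1,\dots,\tau_s$, with $s\le2k$, such that
$\tau_s\cdots\tau_1$ agrees with $\sigma$ on $[k]$. Thus
$(\tau_s\cdots\tau_1w)|_k=(\sigma w)|_k$. The $\tau_t$ do not depend on $w$, so
each $\tau_t\cdots\tau_1w$ is uniform in $X_n$. By \eqref{eq-step} and the union
bound,
\[
\Pr\big[\,d(w|_k,(\sigma w)|_k)>2kR\,\big]\le\frac12 .
\]

Now let $\sigma$ be uniform and independent of $w$. Then $w|_k$ and
$(\sigma w)|_k$ are independent and uniform in $X_k$. So at least half of all
pairs in $X_k\times X_k$ are at distance at most $2kR$, and $z$ exists by
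averaging.
\end{proof}

\begin{lem}[Bochert's argument]
\label{lem-bochert}
Let $P\subseteq\Sym(m)$ satisfy $|P|>m!/\lfloor m/2\rfloor!$. Then some
commutator of two elements of $P^{-1}P$ is a $3$-cycle.
\end{lem}

\begin{proof}
Call $U\subseteq[m]$ \emph{active} if it contains the support of a non-trivial
element of $P^{-1}P$. If $|U|\ge\lfloor m/2\rfloor$, then two elements of $P$ lie
in the same left coset of $\Sym(U)$, so $U$ is active. The empty set is not
active.

Let $U$ be a maximal set that is not active. Then $|U|<\lfloor m/2\rfloor$, so
$[m]\setminus U$ contains the support of a non-trivial $\beta\in P^{-1}P$. Let
$i$ be a point moved by $\beta$. By maximality, $U\cup\{i\}$ contains the support
of a non-trivial $\beta'\in P^{-1}P$, and $\beta'$ moves $i$ because $U$ is not
active. The supports of $\beta$ and $\beta'$ meet in exactly one point, so their
commutator is a $3$-cycle.
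\end{proof}

\begin{props}
\label{prop-extend}
Let $k\ge1$ and $k+2\le m\le n$. Suppose that
\[
p(k+2,R)\ge1-\frac1{4k}\qquad\text{and}\qquad 4n^{m-k}<\lfloor m/2\rfloor!\,.
\]
Then $p(m,16kR)\ge m^{-3}$.
\end{props}

\begin{proof}
Let $z\in X_k$ be given by Lemma \ref{lem-connect}. For $x\in X_m$, put
\[
B(x)=\{\sigma\in\Sym(m) : d((\sigma x)|_k,z)\le2kR\}.
\]
The average of $|B(x)|/m!$ over $x\in X_m$ is at least $1/2$. Therefore
$|B(x)|\ge m!/4$ for at least a third of all $x$.

Fix such an $x$. For every $\sigma\in B(x)$, the tuple $\sigma x$ is within
distance $2kR$ of a tuple $y\in X_m$ with $y|_k=z$. There are at most $n^{m-k}$
tuples $y$ of this kind. So one of them serves all $\sigma$ in a subset
$P\subseteq B(x)$ with
\[
|P|\ge\frac{m!}{4n^{m-k}}>\frac{m!}{\lfloor m/2\rfloor!}.
\]
For $\sigma,\tau\in P$ we have
$\ell_x(\sigma^{-1}\tau)=d(\sigma x,\tau x)\le4kR$. By Lemma \ref{lem-bochert}
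and Property \ref{pr-length}, some $3$-cycle $\gamma\in\Sym(m)$ satisfies
$\ell_x(\gamma)\le16kR$.

There are at most $m^3/3$ $3$-cycles in $\Sym(m)$. Property \ref{pr-conj} and the
union bound now give $\frac{m^3}{3}\,p(m,16kR)\ge\frac13$.
\end{proof}

\section{From some tuples to almost all shorter tuples}
\label{sec-threshold}

Put $N=n-3$. For $0\le r\le N$, let $Y_r$ be the set of quadruples $(a,b,c,S)$ in
which $(a,b,c)\in X_3$ and $S$ is an $r$-element subset of
$[n]\setminus\{a,b,c\}$. Whether $x\in X_{r+3}$ is $R$-good depends only on its
image $(x_1,x_2,x_3,\{x_4,\dots,x_{r+3}\})$ in $Y_r$. We may therefore speak of
$R$-good elements of $Y_r$, and their proportion is $p(r+3,R)$.

\subsection{Deleting a point}

For $1\le r\le N$, define $E\colon L^2(Y_r)\to L^2(Y_{r-1})$ by
\[
(Ef)(a,b,c,S)=\frac1{N-r+1}\sum_{v\notin S\cup\{a,b,c\}}f(a,b,c,S\cup\{v\}).
\]
This operator commutes with the action of $G$, preserves constants and means, and
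has norm at most $1$. The next lemma follows from the known spectrum of the
Johnson scheme \cite{Del}. We include a direct proof.

\begin{lem}
\label{lem-contract}
Let $K\le r\le N$, and let $f\in L^2(Y_r)$ satisfy $E^{r-K}f=0$. Then
\[
\|Ef\|^2\le\Big(1-\frac Kr\Big)\|f\|^2 .
\]
\end{lem}

\begin{proof}
In this proof, $|\cdot|$ and $(\cdot,\cdot)$ denote the norm and inner product of
the counting measure. On $L^2(Y_r)$ put $\partial=(N-r+1)E$. Its adjoint
$\partial^*$ for the counting measure sums over all ways of deleting one point of
$S$. For $1\le r<N$, let $J$ be the operator on $L^2(Y_r)$ that sums over all
ways of exchanging a point of $S$ for a point outside $S\cup\{a,b,c\}$. Then
$\partial\partial^*=(N-r)+J$ and $\partial^*\partial=r+J$ on $L^2(Y_r)$. Hence
\begin{equation}
\label{eq-comm}
|\partial^*h|^2=|\partial h|^2+(N-2r)|h|^2\qquad(h\in L^2(Y_r)).
\end{equation}

Put $c_r=(r-K)(N-r+1)$, and note that $c_{r+1}=c_r+N-2r+K$. We show by induction
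on $r$ that $|\partial f|^2\le c_r|f|^2$ whenever $f\in L^2(Y_r)$ and
$\partial^{r-K}f=0$. If $r=K$, then $f=0$.

Assume the claim for some $r<N$. Let $f\in L^2(Y_{r+1})$ satisfy
$\partial^{r+1-K}f=0$, and put $h=\partial f$. The inductive hypothesis applies
to $h$, so \eqref{eq-comm} gives $|\partial^*h|^2\le c_{r+1}|h|^2$. Therefore
\[
|h|^2=(f,\partial^*h)\le\sqrt{c_{r+1}}\,|f|\,|h|,
\]
which is the claim for $r+1$.

Finally, $Y_r$ has $(N-r+1)/r$ times as many elements as $Y_{r-1}$. Returning to
probability measures, we get
\[
\|Ef\|^2\le\frac{c_r}{(N-r+1)^2}\cdot\frac{N-r+1}{r}\,\|f\|^2
=\frac{r-K}{r}\,\|f\|^2.\qedhere
\]
\end{proof}

\subsection{The random walk}

Let $G$ act on a finite set $Z$, and write $f^g(z)=f(zg)$. The lazy random walk
operator on $L^2(Z)$ is
\[
Mf=\frac12f+\frac1{4|A|}\sum_{a\in A}\big(f^a+f^{a^{-1}}\big).
\]
It is self-adjoint, its eigenvalues lie in $[0,1]$, and
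\begin{equation}
\label{eq-dirichlet}
\langle f,f-Mf\rangle=\frac1{4|A|}\sum_{a\in A}\|f-f^a\|^2 .
\end{equation}

\begin{lem}
\label{lem-walk}
Every eigenvalue $\lambda$ of $M$ on $L^2_0(Y_K)$ satisfies
$0\le\lambda^T\le n^{-3}$.
\end{lem}

\begin{proof}
The set $Y_K$ has $q\le n^{K+3}$ elements, and $G$ is transitive on it because
$K+3\le n-2$. Let $f\in L^2_0(Y_K)$ have norm $1$. Then $f$ takes two values that
differ by at least $1$. Join the corresponding points by a simple path in the
Schreier graph. This path has fewer than $q$ edges, so by the Cauchy--Schwarz
inequality the squared increments of $f$ along it add up to at least $1/q$. Hence
$\sum_{a\in A}\|f-f^a\|^2\ge q^{-2}$. By \eqref{eq-dirichlet} and $|A|\le n^2$,
we have $1-\lambda\ge\frac14n^{-2K-8}$. So
$\lambda^T\le\exp(-n^2/4)\le n^{-3}$.
\end{proof}

\subsection{The threshold}

The two lemmas complement each other: deleting points shrinks the part of a
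function that is invisible on $Y_K$, and the random walk shrinks the rest.

\begin{props}
\label{prop-threshold}
Let $m\le n$ and $j$ be positive integers with $m-j\ge K+3$ and
$Kj\ge5m\log m$. If $p(m,R)\ge m^{-3}$, then
\[
p(m-j,R+2T)\ge1-\frac4{m^2}.
\]
\end{props}

\begin{proof}
Put $r=m-3$ and $p=p(m,R)$. Let $\varphi\in L^2(Y_r)$ be equal to $1/p$ on the
$R$-good elements and to $0$ elsewhere. Then $\varphi-1\in L^2_0(Y_r)$ and
$\|\varphi-1\|^2\le1/p\le m^3$. Define
\[
\psi=E^jM^T\varphi\in L^2(Y_{r-j}).
\]

Suppose that $\psi(y)\ne0$, where $y=(a,b,c,S)$. Then there are
$y'=(a,b,c,S')\in Y_r$ with $S'\supseteq S$, and $g\in G$ with $|g|\le T$, such
that $y'g$ is $R$-good. If $u$ is a witness for $y'g$, then $gug^{-1}$ permutes
$a,b,c$ cyclically and fixes $S'$ pointwise. So $y$ is $(R+2T)$-good. In other
words, $\psi$ vanishes at all the remaining elements of $Y_{r-j}$, and therefore
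\begin{equation}
\label{eq-bad}
1-p(m-j,R+2T)\le\|\psi-1\|^2 .
\end{equation}

Let $W$ be the kernel of $E^{r-K}\colon L^2_0(Y_r)\to L^2_0(Y_K)$, and let $V$ be
its orthogonal complement in $L^2_0(Y_r)$. Both subspaces are invariant under
$G$, and hence under $M$. Write $\varphi-1=f_V+f_W$ accordingly. Each summand has
norm at most $m^{3/2}$. Since $E$ and $M$ commute,
\[
\psi-1=E^jM^Tf_V+M^TE^jf_W .
\]

The map $E^{r-K}$ is injective on $V$ and commutes with $M$. So every eigenvalue
of $M$ on $V$ is an eigenvalue of $M$ on $L^2_0(Y_K)$. As $M$ is self-adjoint,
Lemma \ref{lem-walk} gives
\[
\|M^Tf_V\|\le n^{-3}\|f_V\|\le1/m .
\]
Since $r-j\ge K$, Lemma \ref{lem-contract} applies to each of
$f_W,Ef_W,\dots,E^{j-1}f_W$. It gives
\[
\|E^jf_W\|^2\le\Big(1-\frac Km\Big)^j\|f_W\|^2\le e^{-Kj/m}\,m^3\le1/m^2 .
\]
Both $E$ and $M$ have norm at most $1$, so $\|\psi-1\|\le2/m$. Now apply
\eqref{eq-bad}.
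\end{proof}

\section{The diameter of $\Sym(n)$ and $\Alt(n)$: proof of Theorem \ref{thm-diam}}
\label{sec-diam}

\begin{thm}[Theorem \ref{thm-diam}]
\label{thm-diam-COPY}
If $n$ is sufficiently large and $G$ is $\Sym(n)$ or $\Alt(n)$, then
$\diam(G)\le\exp(250\log^2n)$.
\end{thm}

The following lemma is one round of the iteration.

\begin{lem}
\label{lem-round}
Let $2K\le m<n$ and $R\ge T$. Put
\[
j=\Big\lceil\frac{m\log m}{20\log n}\Big\rceil,\qquad m'=\min\{m+j,\,n\}.
\]
If $p(m,R)\ge m^{-3}$, then $p(m',m^2R)\ge(m')^{-3}$.
\end{lem}

\begin{proof}
By \eqref{eq-KT}, we have $Kj\ge5m\log m$ and $m\ge200\log n$. In particular, $m$
is large when $n$ is. Also $j\le m/20+1$, so $m-j\ge K+3$. Put $k=m-j-2$.
Proposition \ref{prop-threshold} and $R\ge T$ give
\[
p(k+2,3R)\ge1-\frac4{m^2}\ge1-\frac1{4k}.
\]
Next, $m'-k\le2j+2\le\frac{m\log m}{10\log n}+4$. Hence
\[
4n^{m'-k}\le n^5m^{m/10}\le e^{m/40}m^{m/10}<m^{m/3}
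\le\lfloor m/2\rfloor!\le\lfloor m'/2\rfloor!\,,
\]
where we used Stirling's formula. Proposition \ref{prop-extend} now gives
$p(m',48kR)\ge(m')^{-3}$, and $48k\le m^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-diam-COPY}]
Put $m_0=2K$ and $R_0=T$. Since $2K\le n-2$, Property \ref{pr-start} gives
$p(m_0,R_0)=1$. Applying Lemma \ref{lem-round} repeatedly, we obtain
$m_0<m_1<\dots<m_s=n$ and $R_{i+1}=m_i^2R_i$ such that
$p(m_i,R_i)\ge m_i^{-3}$ for all $i$.

For $0\le t\le1/20$ we have $\log(1+t)\ge20t/21$. So for $i\le s-2$,
\[
\log\frac{m_{i+1}}{m_i}\ge\log\Big(1+\frac{\log m_i}{20\log n}\Big)
\ge\frac{\log m_i}{21\log n}.
\]
The left-hand sides add up to at most $\log n$. Including the term $i=s-1$, we
get $\sum_{i<s}\log m_i\le21\log^2n+\log n$. Consequently,
\[
\log R_s=\log T+2\sum_{i<s}\log m_i\le242\log^2n+14\log n .
\]
Since $p(n,R_s)>0$, Property \ref{pr-end} shows that every element of $G$ has
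length at most $n(R_s+2n^3)+1\le\exp(250\log^2n)$.
\end{proof}

\begin{conclusion*}
After enlarging the constant to cover small $n$, the bound $\exp(C\log^2n)$ holds
for $\diam(\Sym(n))$ and $\diam(\Alt(n))$ for all $n$.
\end{conclusion*}

\begin{rem}
\label{rem-limits}
A factor $n^{O(\log n)}$ enters the proof in two places. The first is the time
$T$ allowed for mixing tuples of logarithmic length, for which we used nothing
but connectedness. The second is the accumulated cost of the rounds. To reach a
polynomial bound along these lines, one would have to improve both.
\end{rem}

\section{Transitive groups: proof of Theorem \ref{thm-trans}}
\label{sec-trans}

\begin{thm}[Theorem \ref{thm-trans}]
\label{thm-trans-COPY}
There is a constant $C$ such that every transitive permutation group $H$ of
degree $n$ satisfies $\diam(H)\le\exp(C\log^2n)$.
\end{thm}

We use two consequences of the classification. Let $Q$ be a primitive permutation
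group of degree $v\ge2$.

\begin{itemize}
\item[(P1)] (Cameron \cite{Cam}, Mar\'oti \cite{Mar}.) For an absolute constant
$C_0$, either $|Q|\le\exp(C_0\log^2v)$, or, up to isomorphism,
\[
\Alt(u)^r\le Q\le\Sym(u)\wr\Sym(r)
\]
for some $u\ge5$ and $r\ge1$ with $u^r\le v$.
\item[(P2)] (Glasby, Praeger, Rosa and Verret \cite{GPRV}.) The composition
length of $Q$ is at most $\frac83\log_2v$.
\end{itemize}

The next two lemmas are essentially those of Babai and Seress \cite{BS92}. Put
$\delta(H)=2\diam(H)+1$.

\begin{lem}
\label{lem-ext}
If $H$ is finite and $N\trianglelefteq H$, then
$\delta(H)\le\delta(N)\,\delta(H/N)$.
\end{lem}

\begin{proof}
Fix a generating set of $H$, and put $q=\diam(H/N)$. Each coset of $N$ has a
representative of length at most $q$. By Schreier's lemma, $N$ is generated by
elements of length at most $2q+1$. So $\diam(H)\le(2q+1)\diam(N)+q$.
\end{proof}

\begin{lem}
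\label{lem-power}
If $S$ is a finite simple group, then $\diam(S^k)\le22k^3\diam(S)^2$.
\end{lem}

\begin{proof}
Put $q=\diam(S)$ and fix a generating set of $S^k$. If $S$ is abelian, this set
contains a basis, so the diameter is at most $kq$. Assume now that $S$ is
non-abelian and that $k\ge2$.

Fix a coordinate $i$. For each $i'\ne i$, Schreier's lemma applied to the kernel
of the $i'$-th projection gives an element of length at most $3q$ that is trivial
in coordinate $i'$ and non-trivial in coordinate $i$.

Suppose that $g$ and $h$ are non-trivial in coordinate $i$. The conjugates of a
non-trivial element generate $S$, and $S$ has trivial centre. So there is $t$
with $|t|\le q$ such that $[g,tht^{-1}]$ is non-trivial in coordinate $i$. This
commutator is trivial in every coordinate in which $g$ or $h$ is.

Combine the $k-1$ elements in pairs in this way, in at most
$\lceil\log_2k\rceil$ rounds. Each round turns a length bound $L$ into $4L+4q$.
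We obtain a non-trivial element of the $i$-th factor of length at most $20k^2q$.
Its conjugates have length at most $22k^2q$ and generate that factor. Hence every
element of each factor has length at most $22k^2q^2$.
\end{proof}

\begin{lem}
\label{lem-subdirect}
Let $B$ be a finite group with composition factors $S_1,\dots,S_l$. If $k\le n$
and $L\le B^k$ projects onto every factor, then
$\delta(L)\le\prod_{j=1}^l45n^3\diam(S_j)^2$.
\end{lem}

\begin{proof}
Let $B=B_0\triangleright\dots\triangleright B_l=1$ have factors
$B_{j-1}/B_j=S_j$, and put $L_j=L\cap B_j^k$. Then $L_{j-1}/L_j$ embeds in
$S_j^k$. Since $L_{j-1}$ is subnormal in $L$, each of its projections is
subnormal in $B$, and hence in $B_{j-1}$. Its image in $S_j$ is therefore trivial
or all of $S_j$. A subdirect product of copies of a simple group is isomorphic to
a direct power of that group. So $L_{j-1}/L_j\cong S_j^{k'}$ for some $k'\le n$.
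Apply Lemmas \ref{lem-ext} and \ref{lem-power}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-trans-COPY}]
We may assume that $n\ge2$. Take a chain $H=H_0>H_1>\dots>H_s$ in which $H_s$ is
a point stabilizer and each term is maximal in the preceding one. Put
$v_i=[H_{i-1}:H_i]$, so that $v_1\cdots v_s=n$. Let $Q_i$ be the primitive group
of degree $v_i$ induced by $H_{i-1}$ on the cosets of $H_i$. Let $N_i$ be the
core of $H_i$ in $H$. Thus $N_0=H$ and $N_s=1$.

The natural map $\pi\colon N_{i-1}\to Q_i$ has image $B\trianglelefteq Q_i$. Let
$t$ run over representatives of the cosets $H_{i-1}t$ in $H$; there are at most
$n$ of them. The maps $g\mapsto\pi(tgt^{-1})$ send $N_{i-1}$ onto $B$, and their
common kernel is $N_i$. So Lemma \ref{lem-subdirect} applies to $N_{i-1}/N_i$.
Together with Lemma \ref{lem-ext}, it gives
\begin{equation}
\label{eq-trans}
\log\delta(H)\le\sum_{i=1}^s\sum_S\big(\log(45n^3)+2\log\diam(S)\big),
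\end{equation}
where $S$ runs over the composition factors of $Q_i$, with multiplicity.

By (P2), the double sum has at most $\frac83\log_2n$ terms. The summands
$\log(45n^3)$ therefore contribute $O(\log^2n)$.

In the first case of (P1), we have
$\sum_S\log\diam(S)\le\log|Q_i|\le C_0\log^2v_i$. In the second case,
$\Alt(u)^r$ has index at most $2^rr!$ in $Q_i$, and $r\log u\le\log v_i$. By
Theorem \ref{thm-diam},
\[
\sum_S\log\diam(S)\le O(r\log^2u)+\log(2^rr!)=O(\log^2v_i).
\]
Since $\sum_i\log^2v_i\le\log^2n$, the right-hand side of \eqref{eq-trans} is
$O(\log^2n)$.
\end{proof}

\section{Short laws: proof of Theorem \ref{thm-laws}}
\label{sec-laws}

\begin{thm}[Theorem \ref{thm-laws}]
\label{thm-laws-COPY}
There is a constant $C$ such that $\alpha(n)\le\exp(C\log^2n)$ for all $n\ge2$.
\end{thm}

We follow the construction of Kozma and Thom \cite{KT}, using the statement (P1)
quoted above. Let $F_2=\langle a,b\rangle$. A word $w$ \emph{vanishes} on a pair
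$(g,h)$ of group elements if $w(g,h)=1$.

\begin{lem}[{\cite[Lemma 2.2]{KT}}]
\label{lem-KT}
Let $w_1,\dots,w_s\in F_2$ be non-trivial. There is a non-trivial $w\in F_2$ of
length at most $16s^2\max_i|w_i|$ that vanishes on every pair on which some $w_i$
vanishes.
\end{lem}

\begin{lem}
\label{lem-w0}
There is a constant $C_1$ such that, for all large $n$, some non-trivial
$w_0\in F_2$ of length at most $\exp(C_1\log^2n)$ vanishes on every pair that
generates
\begin{itemize}
\item a group of order at most $\exp(C_0\log^2n)$, or
\item a group isomorphic to $\Alt(u)$ or $\Sym(u)$ with $5\le u\le n$.
\end{itemize}
\end{lem}

\begin{proof}
By Theorem \ref{thm-diam}, the diameters of the groups of the second kind are
bounded by an integer $\Delta=\exp(O(\log^2n))$. Let $H$ be one of these groups,
generated by $A=\{g,h\}$, and consider the operator $M$ on $L^2(H)$.

If $f\in L^2_0(H)$ has norm $1$, then the average of $\|f-f^x\|^2$ over $x\in H$
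is $2$. By the triangle inequality, one of the two generators moves $f$ by at
least $1/\Delta$. By \eqref{eq-dirichlet}, the eigenvalues of $M$ on $L^2_0(H)$
are at most $1-1/(8\Delta^2)$.

Put $t=8n^2\Delta^2$. Let $v\in F_2$ be a product of $t$ independent letters,
each equal to $1$ with probability $1/2$ and to each of $a^{\pm1},b^{\pm1}$ with
probability $1/8$. For every $x\in H$,
\[
\Pr[v(g,h)=x]\ge\frac1{|H|}-e^{-n^2}\ge\frac1{2|H|}.
\]
Let $l$ be the odd member of $\{u-1,u\}$. The $l$-cycles make up at least $1/n$
of $H$. So, with probability at least $1/(2n)$, the element $v(g,h)$ is
non-trivial and has order at most $n$.

Take $n^3$ independent copies of $v$. For a given pair, they all fail with
probability at most $e^{-n^2/2}$. There are at most $n(n!)^2<e^{n^2/2}$ pairs to
consider, so some choice of $n^3$ words succeeds for every pair. Apply Lemma
\ref{lem-KT} to the following words: the powers $v^i$ with $1\le i\le n$ of the
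non-trivial chosen words, and the powers $a^i$ with
$1\le i\le\exp(C_0\log^2n)$.
\end{proof}

\begin{lem}
\label{lem-wreath}
The group $\Sym(u)\wr\Sym(r)$ satisfies a non-trivial law of length at most
$3\alpha(u)\alpha(r)$.
\end{lem}

\begin{proof}
Let $w$ and $v$ be shortest laws of $\Sym(u)$ and $\Sym(r)$, respectively. Choose
$c\in\{a,b\}$ that does not commute with $v$. Maximal cyclic subgroups of $F_2$
are malnormal, so $v$ and $cvc^{-1}$ do not commute. Hence they freely generate a
free group, and $w(v,cvc^{-1})\ne1$. In the wreath product, the words $v$ and
$cvc^{-1}$ take values in $\Sym(u)^r$, where $w$ is a law.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-laws-COPY}]
Fix a large $n_0$. Choose $C\ge\max\{C_1+1,5\}$ so that the assertion holds for
$2\le n<n_0$. We argue by induction on $n\ge n_0$.

A word vanishes on a pair in $\Sym(n)$ as soon as it vanishes on the restriction
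of that pair to each orbit. Consider the transitive group generated by such a
restriction. If it is imprimitive, then it embeds in $\Sym(u)\wr\Sym(r)$ for some
\begin{equation}
\label{eq-ur}
u,r\ge2,\qquad ur\le n .
\end{equation}
If it is primitive, then by (P1) it either embeds in such a wreath product or is
covered by Lemma \ref{lem-w0}.

Apply Lemma \ref{lem-KT} to $w_0$ and to the laws given by Lemma
\ref{lem-wreath} for all $(u,r)$ satisfying \eqref{eq-ur}. There are at most
$n^2$ words, so
\[
\alpha(n)\le16n^4\max\Big\{\exp(C_1\log^2n),\ 3\max_{u,r}\alpha(u)\alpha(r)\Big\}.
\]
For $(u,r)$ satisfying \eqref{eq-ur}, convexity gives
\[
\log^2u+\log^2r\le\log^2(n/2)+\log^22\le\log^2n-\log n .
\]
By induction, $\alpha(u)\alpha(r)\le n^{-C}\exp(C\log^2n)$. For large $n_0$ we
have $48n^4\le n^5$ and $16n^4\le\exp(\log^2n)$. Hence
$\alpha(n)\le\exp(C\log^2n)$.
\end{proof}

\begin{thebibliography}{EMST26}

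\bibitem[BBS04]{BBS}
L. Babai, R. Beals and \'A. Seress, \emph{On the diameter of the symmetric group:
polynomial bounds}, Proc. 15th ACM--SIAM Symposium on Discrete Algorithms (2004),
1108--1112.

\bibitem[BS88]{BS88}
L. Babai and \'A. Seress, \emph{On the diameter of Cayley graphs of the symmetric
group}, J. Combin. Theory Ser. A 49 (1988), 175--179.

\bibitem[BS92]{BS92}
L. Babai and \'A. Seress, \emph{On the diameter of permutation groups}, European
J. Combin. 13 (1992), 231--243.

\bibitem[BMM26]{BMM}
A. Beker, L. Mili\'cevi\'c and R. Mrazovi\'c, \emph{A note on the shortest law
for the symmetric group}, arXiv:2607.08557.

\bibitem[Boc89]{Boc}
A. Bochert, \emph{Ueber die Zahl der verschiedenen Werthe, die eine Function
gegebener Buchstaben durch Vertauschung derselben erlangen kann}, Math. Ann. 33
(1889), 584--590.

\bibitem[BR10]{BR}
K. Bou-Rabee, \emph{Quantifying residual finiteness}, J. Algebra 323 (2010),
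729--737.

\bibitem[BM11]{BM}
K. Bou-Rabee and D. B. McReynolds, \emph{Asymptotic growth and least common
multiples in groups}, Bull. London Math. Soc. 43 (2011), 1059--1068.

\bibitem[BK97]{BK}
J. Bourgain and G. Kalai, \emph{Influences of variables and threshold intervals
under group symmetries}, Geom. Funct. Anal. 7 (1997), 438--461.

\bibitem[Bra24]{Bra}
H. Bradford, \emph{On the spectrum of residual finiteness growth functions},
arXiv:2402.03556.

\bibitem[Bus09]{Bus}
N. V. Buskin, \emph{Economical separability in free groups}, Sib. Math. J. 50
(2009), 603--608.

\bibitem[Cam81]{Cam}
P. J. Cameron, \emph{Finite permutation groups and finite simple groups}, Bull.
London Math. Soc. 13 (1981), 1--22.

\bibitem[Dar25]{Dar}
A. Darbinyan, \emph{A robust family of residually finite groups; spectra of
residual finiteness growth, computability properties, and other applications},
with an appendix by A. Darbinyan and E. Rauzy, arXiv:2508.11973.

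\bibitem[Del73]{Del}
P. Delsarte, \emph{An algebraic approach to the association schemes of coding
theory}, Philips Res. Rep. Suppl. 10 (1973).

\bibitem[EMST26]{EMST}
S. Eberhard, E. Maini, L. Sabatini and G. Tracey, \emph{Diameter bounds for
arbitrary finite groups and applications}, arXiv:2604.15303.

\bibitem[FK96]{FK}
E. Friedgut and G. Kalai, \emph{Every monotone graph property has a sharp
threshold}, Proc. Amer. Math. Soc. 124 (1996), 2993--3002.

\bibitem[GPRV18]{GPRV}
S. P. Glasby, C. E. Praeger, K. Rosa and G. Verret, \emph{Bounding the
composition length of primitive permutation groups and completely reducible
linear groups}, J. London Math. Soc. 98 (2018), 557--572.

\bibitem[HS14]{HS}
H. A. Helfgott and \'A. Seress, \emph{On the diameter of permutation groups},
Ann. of Math. 179 (2014), 611--658.

\bibitem[KT16]{KT}
G. Kozma and A. Thom, \emph{Divisibility and laws in finite simple groups}, Math.
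Ann. 364 (2016), 79--95; arXiv:1403.2324.

\bibitem[Mar02]{Mar}
A. Mar\'oti, \emph{On the orders of primitive groups}, J. Algebra 258 (2002),
631--640.

\bibitem[Pyb93]{Pyb}
L. Pyber, \emph{On the orders of doubly transitive permutation groups, elementary
estimates}, J. Combin. Theory Ser. A 62 (1993), 361--366.

\end{thebibliography}

\end{document}
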